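\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\epsilon}
\newcommand{\op}{\operatorname}
\newcommand{\con}{\overline}
\newcommand{\bigo}{\mathcal{O}}
\newcommand{\negl}{\mathcal{O}(k^{-\infty})}
\newcommand{\Hilb}{\mathcal{H}}
\newcommand{\Fock}{\mathcal{F}}
\newcommand{\Lau}{\mathcal{G}}
\newcommand{\lag}{\mathcal{L}}
\newcommand{\BB}{\mathsf{B}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\bx}{\mathbf{x}}

\begin{document}

\title{The Laughlin phase on a compact surface}
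\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study fermions in the lowest Landau level of a compact Riemann surface, of any genus and with any metric, interacting through Haldane's pseudopotential. We prove that in the large field limit the spectral gap converges to the gap of the plane, which was recently shown to be positive. At filling $1/3$ we then establish the main predictions of the theory of the fractional quantum Hall effect on surfaces. The ground states are locally indistinguishable, the Hall conductance is $1/3$ for every value of the Aharonov--Bohm fluxes, and the density has the expansion predicted by Can, Laskin and Wiegmann, including the gravitational anomaly.
\end{abstract}

\section{Introduction}

In a strong magnetic field, a Landau level of a compact manifold has three basic properties. It is isolated by spectral gaps, its dimension is a Riemann--Roch number, and the kernel of its projector has a local asymptotic expansion. We refer to Charles \cite{Ch,Ch2} for the general theory. On a surface, these properties underlie the integer quantum Hall effect, in which non-interacting electrons fill some levels completely.

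In the fractional effect, a level is only partly filled and the gap has to be created by the interaction. The standard model is Haldane's Hamiltonian \cite{Ha}, whose ground states at filling $1/3$ are the Laughlin states \cite{La}. The main reason for putting this model on a Riemann surface \cite{WN,IL} is the prediction of \emph{topological order}: in genus $g$ there should be $3^g$ ground states, protected by a gap, which no local measurement can tell apart. Their response to fluxes and to curvature should be given by universal rational coefficients \cite{CLW,FK,Kl16}.

The number of ground states is known \cite{KZ1}, and the gap was recently established for the round sphere and the plane \cite{OAI}. Starting from these two results, we prove the following for every compact Riemann surface and every metric.
\begin{enumerate}
\item The spectral gap converges to that of the plane. In particular it is positive, uniformly in the field and in the number of particles.
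\item The Laughlin states are locally indistinguishable and their correlations decay rapidly.
\item They form a Hilbert space which is asymptotically the space of theta functions of level $3$. Consequently the Hall conductance is $1/3$, without any average over fluxes.
\item Their density has the predicted three-term expansion. Hence the Liouville action appears in their partition function, with the coefficient corresponding to central charge $-8$.
\end{enumerate}

\subsection{Haldane's Hamiltonian}

\subsubsection*{Definition}

Let $M$ be a compact connected Riemann surface of genus $g$, with canonical bundle $K$. Let $L$ and $A$ be Hermitian holomorphic line bundles with curvatures $\frac1i\om$ and $\frac1i a\om$, where $\om>0$ and $a\in\mathcal C^\infty(M)$. The form $\om$ is the area form of a conformal metric. We denote its Gauss curvature by $S$ and define $\Box$ by $i\partial\con\partial f=(\Box f)\om$, so that $\Box=\frac12\op{div}\op{grad}$. The lowest Landau level is
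$$\Hilb_k=H^0(M,L_k),\qquad L_k=L^k\otimes A .$$

We work in magnetic units, which means that the metric is multiplied by $k/2$. The distance $d(x,y)$ and the norm of $K$ refer to the rescaled metric, and $L^2$ norms refer to the measure $dx=k\om/2\pi$. On the other hand $S$, $\Box$ and $\mathcal C^r$ norms refer to the original metric. Scalar products are antilinear in the first variable.

Let $\Fock_k=\bigoplus_N\bigwedge^N\Hilb_k$. Its $N$-th summand consists of the antisymmetric holomorphic sections of $L_k^{\boxtimes N}$. Each linear form on $\Hilb_k$ defines an annihilation operator on $\Fock_k$ with the same norm. Let $\psi(x)$ be the one defined by evaluation at $x$. Thus $\psi$ is an operator valued holomorphic section of $L_k$. Since $\psi(x)^2=0$, the section $B=\psi\nabla\psi$ of $L_k^2\otimes K$ is holomorphic too. Haldane's Hamiltonian, in the contact form of \cite{TK}, is
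\begin{equation}\label{eq:H}
H_k=\int_M B(x)^*B(x)\,dx .
\end{equation}
For $N$ particles this reads
$$\langle\Psi,H_k\Psi\rangle=N(N-1)\int|\nabla_1\Psi(x,x,x_3,\dots,x_N)|^2\,dx\,dx_3\cdots dx_N .$$
By antisymmetry, $\ker H_k$ consists of the sections vanishing to order three on the diagonals $x_i=x_j$.

Formula \eqref{eq:H} also makes sense in the Euclidean plane. Here $dx=d^2z/\pi$, and $\Hilb_k$ is replaced by the Bargmann space $\Hilb_\C$ of entire functions which are square integrable for $e^{-|z|^2}d^2z/\pi$. The resulting operator $H_\C$ on $\Fock_\C=\bigwedge\Hilb_\C$ is the sum, over all unordered pairs of particles, of the projector onto relative angular momentum one. It preserves the finite-dimensional spaces of polynomials with given particle number and total degree.

\subsubsection*{Earlier results}

We rely on two theorems. The first is the planar gap \cite[Section 7]{OAI}:
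\begin{equation}\label{eq:plane}
\ga_\C:=\inf\bigl(\op{sp}(H_\C)\setminus\{0\}\bigr)>\tfrac1{25},
\end{equation}
the spectrum being taken on the whole Fock space. Its proof is computer-assisted and has been formalised in Lean. Gao \cite[Corollary 1.3]{Gao} improved the bound to $1/5$; see also \cite{SK}.

The second is the description of the ground states, due to Haldane--Rezayi \cite{HR} for the torus and to Klevtsov and Klevtsov--Zvonkine \cite{Kl19,KZ1,KZ2} in general. Assume that $k$ is large and that $3$ divides $\deg L_k$. Then the largest particle number for which $H_k$ has a kernel is
\begin{equation}\label{eq:N}
N=\tfrac13\deg L_k+1-g .
\end{equation}
We call this kernel $\Lau_k\subset\bigwedge^N\Hilb_k$ the \emph{Laughlin space}. Let $\xi:M^N\to\Jac M$ be the Abel--Jacobi map. There is a line bundle $\Theta\to\Jac M$, whose class is three times the principal polarisation, and a holomorphic morphism $J:\xi^*\Theta\to L_k^{\boxtimes N}$, whose divisor is three times the sum of the diagonals, such that
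\begin{equation}\label{eq:theta}
H^0(\Jac M,\Theta)\to\Lau_k,\qquad \theta\mapsto J\,\xi^*\theta
\end{equation}
is an isomorphism. In particular $\dim\Lau_k=3^g$.

The proof of \eqref{eq:plane} goes through the round sphere and uses its rotation group. Liu and Zhu \cite{LZ} extended the result to certain deformations of the planar Landau level. On tori and cylinders, gaps were known in thin geometries \cite{NWY,WY,SX}. We know of no earlier gap result for large tori of fixed shape, for higher genus, or for compact surfaces of variable curvature.

\subsection{Main results}

All estimates below are uniform when the metrics and the connection of $A$ depend smoothly on a parameter in a compact set. This includes the thresholds on $k$.

\subsubsection*{The gap}

\begin{theo}\label{theo:gap}
Let $\ga_k$ be the smallest non-zero eigenvalue of $H_k$ on $\Fock_k$. Then
$$\lim_{k\to\infty}\ga_k=\ga_\C .$$
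\end{theo}

So the limit depends neither on the topology nor on the geometry. With Gao's bound, for large $k$ the Laughlin space is separated from the rest of the spectrum by at least $1/5$. The same is true of the spaces of zero modes with fewer particles, and any state with more than $N$ particles has energy at least $1/5$.

\subsubsection*{Topological order}

From now on, except in Section \ref{sec:gap}, $k$ is such that $3$ divides $\deg L_k$, and $N$ is given by \eqref{eq:N}. Let $P$ be the orthogonal projector of $\bigwedge^N\Hilb_k$ onto $\Lau_k$, and set $\langle O\rangle=3^{-g}\op{tr}(POP)$.

A \emph{field at $x$} is one of the operators $\psi(x)$, $\nabla\psi(x)$, $\psi(x)^*$, $\nabla\psi(x)^*$, written in unitary frames. A \emph{monomial} is a product of fields which preserves the particle number. Its \emph{support} is the set of points involved.

\begin{theo}\label{theo:order}
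Let $O$ and $O'$ be monomials of bounded length, with supports $\bx$ and $\bx'$. Then, uniformly in the supports,
\begin{gather}
POP=\langle O\rangle P+\negl,\label{eq:ltqo}\\
|\langle OO'\rangle-\langle O\rangle\langle O'\rangle|\leqslant C_\ell\,(1+d(\bx,\bx'))^{-\ell}\qquad\text{for every }\ell.\label{eq:cluster}
\end{gather}
\end{theo}

By \eqref{eq:ltqo}, for any fixed $p$ all Laughlin states have the same $p$-particle reduced density matrix, up to $\negl$ in trace norm. The operators which do act non-trivially on $\Lau_k$ are attached to classes of $H^1(M,\Z)$. They commute up to cube roots of unity, cf.\ Proposition \ref{prop:twist}.

\subsubsection*{Theta functions and Hall conductance}

Give $\Theta$ a metric with translation invariant curvature, give $\Jac M$ its Haar probability measure, and normalise $J$ by $\int_{M^N}|J|^2=1$. Let $\al$ be a real harmonic one-form on $M$, which we also regard as a constant form on $\Jac M$. Replacing the connections $\nabla$ of $A$ and $\Theta$ by $\nabla-i\al$, we obtain a Laughlin space $\Lau_{k,\al}$ and a bundle $\Theta_\al$. They are related by \eqref{eq:theta} with the same $J$. As $\al$ varies, the spaces $\Lau_{k,\al}$ form a subbundle of a trivial Hilbert bundle. The induced connection is the adiabatic, or Berry, connection.

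\begin{theo}\label{theo:hall}
Uniformly in $\al$, the isomorphism $H^0(\Jac M,\Theta_\al)\to\Lau_{k,\al}$ is unitary up to $\negl$, and the curvature of the adiabatic connection is
$$R_\al(\al',\al'')=\frac13\cdot\frac{i}{2\pi}\Bigl(\int_M\al'\wedge\al''\Bigr)\op{id}+\negl .$$
\end{theo}

For a filled Landau level the factor $\frac13$ is replaced by $1$ \cite{ASZ}; this factor is the Hall conductance. Its average over $\al$ and over the ground states is a Chern number, computed in \cite{KZ1,KZ2}. Projective flatness in higher genus is taken as an assumption in \cite[Section 5.4]{Kl16}. See \cite{Eum} for a discussion of the Hall conductance through the theta metric, and \cite{BSSW} for an index approach on thin cylinders. The general quantization theorems for lattice systems \cite{HM,BBDF} have the gap among their hypotheses.

\subsubsection*{Density and gravitational anomaly}

Let $\rho(x)=\langle\psi(x)^*\psi(x)\rangle$. The density of particles with respect to $\om/2\pi$ is $k\rho$. It is the fractional analogue of the Bergman function.

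\begin{theo}\label{theo:density}
We have $k\rho=\frac k3+\frac a3+\frac S2+o(1)$ uniformly on $M$. Moreover, for any $\ep>0$,
\begin{equation}\label{eq:density}
k\rho=\frac k3+\Bigl(\frac a3+\frac S2\Bigr)-\frac1{6k}\,\Box(a+S)+\bigo(k^{-\frac32+\ep})
\end{equation}
in the dual of $\mathcal C^7(M)$.
\end{theo}

The coefficient $-\frac16$ of $\Box S$ is the value at $\nu=\frac13$ of the coefficient $\frac1{12}+\frac14(2-\nu^{-1})$ predicted in \cite{CLW}.

Now let $A$ be trivial, and let $u$ be a real function such that $\om+i\partial\con\partial u=e^\lambda\om$ is positive. For $t\in[0,1]$, multiply the squared norm of $L$ by $e^{-tu}$. Let $\om_t$ and $S_t$ be the corresponding area form and Gauss curvature. The vector space $\Lau_k$ does not change, but its scalar product does. Let $Z_k(t)$ be the $3^g$-th root of the Gram determinant of a fixed basis.

\begin{cor}\label{cor:Z}
For any $\ep>0$,
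\begin{multline*}
\log\frac{Z_k(1)}{Z_k(0)}=-\frac1{2\pi}\int_0^1\!\!\int_M u\Bigl(\frac{k^2}3+\frac{kS_t}2\Bigr)\om_t\,dt\\
+\frac1{12\pi}\int_M\bigl(|d\lambda|^2+4S\lambda\bigr)\om+\bigo(k^{-\frac12+\ep}),
\end{multline*}
where $|d\lambda|$ is computed in the metric of $\om$.
\end{cor}

The first integral is a combination of the Aubin--Yau and Mabuchi functionals, and the second is the Liouville action. This is the expansion predicted in \cite{CLW,FK}. For a filled level its analogue is a theorem \cite{KMMW}, because the point process is then determinantal. The Laughlin state corresponds to a Coulomb gas with Boltzmann factor $\prod|z_i-z_j|^6$. The free energy expansions valid at all temperatures \cite{LS,Se} do not reach the constant term, and the fluid phase of \cite{BL} concerns high temperature.

\begin{rem}
The auxiliary bundle also accounts for higher Landau levels. For $A=K^{-m}$, the ladder operators of \cite{Ch} identify $\Hilb_k$ unitarily with the $m$-th level of $L^k$, to which $H_k$ can then be transported. On the other hand, our results concern the interaction \eqref{eq:H} only. We claim nothing about Coulomb repulsion or about the Laughlin states at fillings $1/5,1/7,\dots$
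\end{rem}

\subsection{Method}

The difficulty in Theorem \ref{theo:gap} is that a non-zero eigenvalue could a priori be arbitrarily small. Every error must therefore be bounded by the energy of the state, and not by its norm. We work with $b(x)=B(x)\Psi$ instead of $\Psi$. This function solves an eigenvalue equation which can be localised in $x$, and it can be carried to the plane by a contraction of Taylor series. Dilating a one-particle contraction to an isometry of Fock spaces is a classical device \cite{Le}, which was applied to the Laughlin gap in \cite{LZ}.

The other results come from one inequality, Lemma \ref{lem:key}. It is proved by the method of Lieb--Robinson and Hastings--Koma \cite{LR,HK}. We combine it with twist operators in the spirit of \cite{LSM,WN,BBDF}, which we build from Berezin--Toeplitz operators. This gives Theorem \ref{theo:order}, and then screening sum rules of the kind surveyed in \cite{Ma}. These sum rules close the Ward identity of the Coulomb gas \cite{ZW,AHM}, whose formal expansion is the basis of \cite{CLW}.

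\subsubsection*{Outline of the paper}

Section \ref{sec:prel} collects facts on the Bergman kernel and the Green function. Theorem \ref{theo:gap} is proved in Section \ref{sec:gap} and Theorem \ref{theo:order} in Section \ref{sec:order}. The sum rules are derived in Section \ref{sec:sum}. They are applied to Theorem \ref{theo:hall} in Section \ref{sec:hall}, and to Theorem \ref{theo:density} and its corollary in Section \ref{sec:density}.

\section{Preliminaries}\label{sec:prel}

We usually write $H$ for $H_k$. The letters $C$ and $c$ denote positive constants independent of $k$.

\subsection{Normal charts}

Each $x_0\in M$ is the centre of a \emph{normal chart}. This is a holomorphic coordinate $\zeta$, on a disc of uniform size, together with holomorphic frames of $L$ and $A$ whose squared norms $e^{-\varphi_L}$ and $e^{-\varphi_A}$ satisfy
\begin{equation}\label{eq:normal}
\begin{split}
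\varphi_L&=|\zeta|^2+c_4|\zeta|^4+c_5\zeta^3\con\zeta^2+\con c_5\zeta^2\con\zeta^3+\bigo(|\zeta|^6),\\
\varphi_A&=a(x_0)|\zeta|^2+\bigo(|\zeta|^3).
\end{split}
\end{equation}
Write $\om=e^\si i\,d\zeta\wedge d\con\zeta$. Then $S=-\Box\si$, and
\begin{equation}\label{eq:sigma}
\begin{split}
&\si=4c_4|\zeta|^2+6c_5\zeta^2\con\zeta+6\con c_5\zeta\con\zeta^2+\bigo(|\zeta|^4),\\
&S(x_0)=-4c_4,\qquad\partial_\zeta S(x_0)=-12c_5 .
\end{split}
\end{equation}
The magnetic coordinate is $z=k^{1/2}\zeta$. In this coordinate the rescaled metric is $e^\si|dz|^2$, we have $dx=e^\si d^2z/\pi$, and the weight of $L_k$ is $\varphi=k\varphi_L+\varphi_A$. Both functions $F=\varphi-|z|^2$ and $F=\si$ satisfy
\begin{equation}\label{eq:radial}
F=\bigo\bigl(k^{-1}(1+|z|)^4\bigr),\qquad F=\text{radial function}+\bigo\bigl(k^{-\frac32}(1+|z|)^5\bigr).
\end{equation}
These estimates may be differentiated once in $z$, which lowers the power of $1+|z|$ by one.

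\subsection{The Bergman kernel}

Let $\Pi$ be the orthogonal projector onto $\Hilb_k$ and $\Pi(x,y)$ its kernel with respect to $dx$. Let $T_f=\Pi f\Pi$. We use the following standard facts \cite{MM,MM15,De,Ch}.
\begin{itemize}
\item[(P1)] $\Pi(x,y)$ and its covariant derivatives of order at most one in each variable are $\bigo(e^{-cd(x,y)})$.
\item[(P2)] In a normal chart, $\Pi(z,w)\to e^{z\con w}$ uniformly on compact subsets of $\C^2$, and uniformly in the centre of the chart.
\item[(P3)] Let $U\subset M$ be a fixed open set. If an $L^2$ section $s$ is holomorphic on $U$, then $\Pi s-s$ and its covariant derivative are $\negl\|s\|$ on compact subsets of $U$.
\item[(P4)] $T_fT_{f'}=T_{ff'}+k^{-1}T_{f''}+\bigo(k^{-2})$ for some smooth function $f''$, and $ik[T_f,T_{f'}]=T_{\{f,f'\}}+\bigo(k^{-1})$, where $\{f,f'\}\om=df\wedge df'$.
\end{itemize}
To obtain (P3), one uses (P1) to replace $s$ by $\chi s$, with $\chi$ a cutoff supported in $U$. One then applies the exponentially weighted $L^2$ estimate to the minimal solution $s'=\chi s-\Pi(\chi s)$ of $\con\partial s'=s\,\con\partial\chi$.

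The anticommutator of $\psi(x)$ and $\psi(y)^*$ is $\Pi(x,y)$. So by (P1) the fields are uniformly bounded operators, and the anticommutator of a field at $x$ with a field at $y$ is a scalar of size $\bigo(e^{-cd(x,y)})$. The same is true in the plane.

\subsection{The Green function}

Let $G(x,y)$ be the symmetric Green function of $M$, normalised so that $G-\log|\zeta-\zeta'|^2$ is smooth in charts and $\int G(x,\cdot)\,\om=0$. It is bounded above. Let $\eta_1,\dots,\eta_g$ be holomorphic one-forms with $i\int\eta_l\wedge\con\eta_m=\delta_{lm}$, and define $\beta$ by $\beta\om=2\pi i\sum\eta_l\wedge\con\eta_l$. Off the diagonal of $M^2$ we have the classical formula \cite{Ar}
\begin{equation}\label{eq:green}
i\partial\con\partial G=-\frac{\om_x+\om_y}{\deg L}+2\pi i\sum_l\bigl(\eta_l(x)\wedge\con\eta_l(y)+\eta_l(y)\wedge\con\eta_l(x)\bigr).
\end{equation}
Take the linear coordinates $\xi_l$ on $\Jac M$ in which the Abel--Jacobi map satisfies $d\xi_l=\sum_i\eta_l(x_i)$. The metric of $\Theta$ has the local weight $6\pi|\xi|^2$. It follows that
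\begin{equation}\label{eq:J}
\begin{split}
&|J|^2=\text{const}\cdot\exp\Bigl(3\sum_{i<j}G(x_i,x_j)+\sum_ih(x_i)\Bigr),\\
&\Box h=3\beta+\frac{3(N-1)}{\deg L}-k-a .
\end{split}
\end{equation}
Indeed, $h$ exists by \eqref{eq:N}. The ratio of $|J|^2$ to the exponential is smooth and positive on $M^N$, and its logarithm is pluriharmonic by \eqref{eq:green}.

\section{The gap}\label{sec:gap}

\subsection{An equation for the pair amplitude}

For $\Psi\in\Fock_k$, let $\BB\Psi$ be the section $x\mapsto B(x)\Psi$ of $L_k^2\otimes K\otimes\Fock_k$. So $H=\BB^*\BB$. On the $L^2$ sections of this bundle define
$$(\lag b)(x)=Hb(x)+\int Q(x,y)\,b(y)\,dy,\qquad Q(x,y)=[B(x),B(y)^*].$$
We have $Q(x,y)^*=Q(y,x)$ and $\|Q(x,y)\|\leqslant Ce^{-cd(x,y)}$. Hence $\lag$ is self-adjoint and $\lag\geqslant-C$. Commuting $B(x)$ through \eqref{eq:H} and using $[B(x),B(y)]=0$, we get
\begin{equation}\label{eq:inter}
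\lag\BB=\BB H .
\end{equation}

The same definitions in the plane give operators $\BB_\C$ and $\lag_\C$, the first being defined on polynomial states. We extend them to $\Fock_\C\otimes\mathcal E$ for any finite-dimensional Hilbert space $\mathcal E$. The next lemma is a local form of the planar gap. Its left-hand side is a quadratic form, which may take the value $+\infty$.

\begin{lemme}\label{lem:planar}
For $\ga<\ga_\C$ there exists $C$, independent of $\mathcal E$, with the following property. For any $L^2$ function $b:\C\to\Fock_\C\otimes\mathcal E$ and any $\delta$-Lipschitz function $\chi:\C\to[0,1]$,
$$\langle\chi b,(\lag_\C-\ga)\chi b\rangle\geqslant-C\bigl(\delta^2\|b\|^2+\op{dist}(b,\op{Im}\BB_\C)^2\bigr).$$
\end{lemme}

\begin{proof}
Let $E_-$ and $E_+$ be the spectral projectors of $\lag_\C$ for $(-\infty,\ga]$ and $[\ga_\C,\infty)$. The image of $\BB_\C$ is spanned by the vectors $\BB_\C\Phi$, where $\Phi$ is an eigenvector of $H_\C$ with non-zero eigenvalue. By \eqref{eq:inter} it is contained in the image of $E_+$.

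The commutator $[\lag_\C,\chi]$ has kernel $(\chi(w)-\chi(z))Q_\C(z,w)$, so its norm is at most $C\delta$ by Schur's test. The identity
$$E_-\chi E_+=-\int_0^\infty e^{s\lag_\C}E_-[\lag_\C,\chi]E_+e^{-s\lag_\C}\,ds$$
gives $\|E_-\chi E_+\|\leqslant C\delta/(\ga_\C-\ga)$. Therefore $\|E_-\chi b\|\leqslant C\delta\|b\|+\op{dist}(b,\op{Im}\BB_\C)$. We conclude with $\lag_\C-\ga\geqslant-CE_-$.
\end{proof}

\subsection{From the surface to the plane}

\begin{prop}\label{prop:transfer}
Let $\ga<\ga_\C$ and $r\geqslant2$. For each $k$, let $\Psi\in\Fock_k$ be such that $b=\BB\Psi$ satisfies
\begin{equation}\label{eq:mass}
\int_{d(x,y)\leqslant r}\|b(y)\|^2dy\leqslant1\qquad\text{for all }x\in M .
\end{equation}
In a normal chart, whose centre may depend on $k$, let $\chi$ be equal to $1$ for $|z|\leqslant2r$, to $0$ for $|z|\geqslant3r$, and affine in $|z|$ in between. Then
$$\liminf_{k\to\infty}\ \langle\chi b,(\lag-\ga)\chi b\rangle\geqslant-C/r,$$
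where $C$ depends only on $\ga$.
\end{prop}

No assumption is made on the norm of $\Psi$.

\begin{proof}
Define $t>0$ by $t^2=1-r^{-3}$, and let $m$ be a large integer. In this proof $o(1)$ denotes a quantity which tends to zero when first $k\to\infty$ and then $m\to\infty$, with $r$ fixed. It is uniform for $z,w$ in compact sets. The constants $C$ do not depend on $r$ or $m$.

In the holomorphic frames of the chart, write
$$\psi(z)=\sum_j a_j\frac{z^j}{\sqrt{j!}},\qquad b(z)=\psi(z)\psi'(z)\Psi=\sum_pb_pz^p .$$
By (P2), $a_ia_j^*+a_j^*a_i\to\delta_{ij}$. The holomorphic functions $\psi$ and $b$ are bounded on each compact set, uniformly for large $k$. For $b$ this follows from \eqref{eq:mass} and the mean value inequality. So truncating either series at order $m$ changes it by $o(1)$.

We shall also use the weighted components
$$\psi^\sharp=e^{-|z|^2/2}\psi,\qquad\psi_1^\sharp=\sqrt2\,e^{-|z|^2/2}(\psi'-\con z\psi),\qquad B^\sharp=\psi^\sharp\psi_1^\sharp,$$
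as well as $b^\sharp=\sqrt2\,e^{-|z|^2}b$ and $Q^\sharp(z,w)=[B^\sharp(z),B^\sharp(w)^*]$. In the plane these are the components in unitary frames. On $M$ they are so up to $o(1)$.

\smallskip
\emph{Step 1: an isometry.} Define $T:\Hilb_k\to\Hilb_\C$ by sending $s$ to the Taylor polynomial of degree $m$ of $t\,s(tz)$. Since $t<1$ and the Gram matrix of $a_0,\dots,a_m$ tends to the identity, $T$ is a contraction for large $k$. Then $s\mapsto(Ts,(1-T^*T)^{1/2}s)$ is an isometry into $\Hilb_\C\oplus\Hilb_k$. Its exterior powers form an isometry $\Gamma:\Fock_k\to\Fock_\C\otimes\mathcal E$, with $\mathcal E=\Fock_k$. The planar field $\psi_\C(z)=\sum\hat a_jz^j/\sqrt{j!}$ satisfies
\begin{equation}\label{eq:loss}
\hat a_j\Gamma=t^{j+1}\Gamma a_j\quad(j\leqslant m),\qquad\hat a_j\Gamma=0\quad(j>m).
\end{equation}
We set
$$\hat b(z)=\Gamma\,t^3\sum_{p<m}b_p\,(tz)^p,\qquad q(z)=t^3e^{-|z|^2/r^3}.$$
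Then
\begin{equation}\label{eq:bhat}
\hat b^\sharp(z)=\Gamma\bigl(q(z)\,b^\sharp(tz)+o(1)\bigr),\qquad B^\sharp_\C(z)\Gamma=\Gamma\bigl(q(z)B^\sharp(tz)+o(1)\bigr).
\end{equation}

\emph{Step 2: $\hat b$ is close to the image of $\BB_\C$.} Choose a centred disc which carries at least half of the squared norm of each $z^pe^{-|z|^2}$, $p\leqslant m$. These functions are orthogonal on the disc. Hence $\|\hat b\|^2$ and $\|z\hat b\|^2$ are at most twice the integrals over the disc of $q^2\|b^\sharp(tz)\|^2$ and $|z|^2q^2\|b^\sharp(tz)\|^2$. Cut the disc into squares of side $r/2$ and use \eqref{eq:mass}. For large $k$ this gives
\begin{equation}\label{eq:norms}
\|\hat b\|^2\leqslant Cr,\qquad\|z\hat b\|^2\leqslant Cr^4 .
\end{equation}

On polynomials in $z$ with values in $\Fock_\C\otimes\mathcal E$, consider the total degree
$$\mathcal D=z\partial_z+1+\sum_jj\,\hat a_j^*\hat a_j .$$
We have $\langle\hat b,(z\partial_z+1)\hat b\rangle=2\|z\hat b\|^2$, and $\|\hat a_j\Gamma\|\leqslant2t^j$ for large $k$. So \eqref{eq:norms} implies $\langle\hat b,\mathcal D\hat b\rangle\leqslant Cr^7$.

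The coefficient of $z^p$ in $\psi_\C\psi_\C'$ is a combination of the products $\hat a_i\hat a_j$ with $i+j=p+1$. This has two consequences. First, $\mathcal D\,\BB_\C=\BB_\C\sum j\,\hat a_j^*\hat a_j$, so the spectral projectors of $\mathcal D$ preserve $\op{Im}\BB_\C$. Second, by \eqref{eq:loss}, the difference $\BB_\C\Gamma\Psi-\hat b$ contains only powers $z^p$ with $p\geqslant m$. Therefore
$$1_{\mathcal D\leqslant m}\,\hat b=1_{\mathcal D\leqslant m}\,\BB_\C\Gamma\Psi\in\op{Im}\BB_\C .$$
This identity is exact, which is why the norm of $\Psi$ plays no role. Markov's inequality now yields
\begin{equation}\label{eq:dist}
\op{dist}(\hat b,\op{Im}\BB_\C)^2\leqslant Cr^7/m=o(1).
\end{equation}

\emph{Step 3: comparison of the quadratic forms.} By \eqref{eq:loss}, for large $k$ and all $z\in\C$ we have $\|B^\sharp_\C(z)\Gamma\|\leqslant C(1+|z|)e^{-|z|^2/r^3}$. So $\Gamma^*H_\C\Gamma$ is bounded independently of $k$ and $m$, and the integral defining it has uniformly small tails. Using \eqref{eq:bhat} and $q^2\leqslant t^2$, and changing variables from $z$ to $tz$, we obtain
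\begin{equation}\label{eq:Hcomp}
\Gamma^*H_\C\Gamma\leqslant H+o(1).
\end{equation}

Next let $|z|,|w|\leqslant4r$. Then $(1-t^2)(1+|z|+|w|)^2\leqslant C/r$. So $q(z)=1+\bigo(1/r)$ and, by \eqref{eq:loss},
$$\psi^\sharp_\C(z)\Gamma=\Gamma\bigl(\psi^\sharp(tz)+\bigo(1/r)+o(1)\bigr),$$
with the same formula for $\psi_1^\sharp$. The planar anticommutators are polynomials in $z-w$ and $\con z-\con w$, multiplied by $\exp(z\con w-\frac12|z|^2-\frac12|w|^2)$. Replacing $(z,w)$ by $(tz,tw)$ changes them by $\bigo(r^{-1}e^{-|z-w|})$. By (P2), the anticommutators on $M$ differ from the planar ones by $o(1)$.

After normal ordering, $Q^\sharp(z,w)$ is a universal sum of terms of two kinds. The first kind is a product of two anticommutators. The second is an anticommutator times a creation field at $w$ times an annihilation field at $z$. Consequently
\begin{equation}\label{eq:Qcomp}
\Gamma^*Q^\sharp_\C(z,w)\Gamma=Q^\sharp(tz,tw)+\bigo(r^{-1}e^{-|z-w|})+o(1).
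\end{equation}

Set $\hat\chi(z)=\chi(tz)$. It is supported in $|z|\leqslant4r$, and $\|\chi b\|\leqslant C$ by \eqref{eq:mass}. From \eqref{eq:bhat}, \eqref{eq:Hcomp}, \eqref{eq:Qcomp} and Schur's test we get
$$\langle\hat\chi\hat b,(\lag_\C-\ga)\hat\chi\hat b\rangle\leqslant\langle\chi b,(\lag-\ga)\chi b\rangle+C/r+o(1).$$
By Lemma \ref{lem:planar} with $\delta=1/r$, together with \eqref{eq:norms} and \eqref{eq:dist}, the left-hand side is at least $-C/r-o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:gap}}

Suppose that along a subsequence $H\Psi=\lambda_k\Psi$, with $\Psi\neq0$ and $0<\lambda_k\leqslant\ga'<\ga<\ga_\C$. Then $b=\BB\Psi$ is non-zero, and $\lag b=\lambda_kb$ by \eqref{eq:inter}. Fix $r\geqslant2$. Choose a point at which the integral in \eqref{eq:mass} is maximal, and normalise $\Psi$ so that this maximum is $1$. Define $\chi$ in a normal chart at this point. For large $k$ we have $\|\chi b\|\geqslant1$.

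By the decay of $Q$,
$$|\langle\chi b,[\lag,\chi]b\rangle|\leqslant\frac Cr\int e^{-c\,d(y,\op{supp}\chi)}\|b(y)\|^2dy\leqslant\frac Cr .$$
The last inequality holds because a ball of radius $jr$ is covered by $Cj^2$ balls of radius $r$. Hence $\langle\chi b,(\lag-\ga)\chi b\rangle\leqslant\ga'-\ga+C/r$. For $r$ large this contradicts Proposition \ref{prop:transfer}. Thus $\liminf\ga_k\geqslant\ga_\C$.

Conversely, let $\Phi$ be a normalised polynomial eigenvector of $H_\C$ with eigenvalue $\lambda>0$. In a normal chart at $x_0$, set $s_j=\partial^j_{\con w}\Pi(\cdot,w)|_{w=0}$. By (P1) and (P2), $s_j$ is $\bigo(e^{-cd(\cdot,x_0)})$, it converges locally to $z^j$, and the Gram matrices converge. Let $\Phi_k\in\Fock_k$ be obtained from $\Phi$ by replacing each $z^j$ by $s_j$. We have $\langle\Phi_k,H\Phi_k\rangle=\|\BB\Phi_k\|^2$ and
$$\|H\Phi_k\|^2=\iint\bigl(\|B(x)B(y)\Phi_k\|^2+\langle B(x)\Phi_k,Q(x,y)B(y)\Phi_k\rangle\bigr)dx\,dy .$$
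By dominated convergence these tend to their planar values $\lambda$ and $\lambda^2$. So $\|(H-\lambda)\Phi_k\|\to0$ while $\|\Phi_k\|\to1$. It follows that $\limsup\ga_k\leqslant\lambda$, and hence $\limsup\ga_k\leqslant\ga_\C$. \qed

\section{Topological order}\label{sec:order}

From here on $k$ is large enough that $\ga_k\geqslant\ga_\C/2$, which is positive by \eqref{eq:plane}.

\subsection{A locality estimate}

The following lemma says that a local operator can bring an excited state back to $\Lau_k$ only if that state has energy nearby.

\begin{lemme}\label{lem:key}
Let $O$ be a monomial of bounded length with support $\bx$. For every $\ell$ and every $\Phi\in\bigwedge^N\Hilb_k$,
$$\|PO(1-P)\Phi\|\leqslant C_\ell\int(1+d(y,\bx))^{-\ell}\,\|B(y)\Phi\|\,dy .$$
\end{lemme}

\begin{proof}
Write $X(t)=e^{itH}Xe^{-itH}$. Fix $y$, and let $f(t,x)$ be the maximum of $\|[B(y),X(t)]\|$ over the fields $X$ at $x$. For such a field, $[H,X]$ is an integral over $x'$ of products of three fields at $x'$, with coefficients $\bigo(e^{-cd(x,x')})$. By the Leibniz rule, for $t\geqslant0$,
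$$f(t,x)\leqslant Ce^{-cd(x,y)}+C\int_0^t\!\!\int e^{-cd(x,x')}f(s,x')\,dx'ds,$$
and similarly for $t\leqslant0$. Apply Gronwall's lemma to $\sup_xe^{cd(x,y)/2}f(t,x)$. This gives $f(t,x)\leqslant Ce^{C|t|-cd(x,y)/2}$, and therefore
$$\|[B(y),O^*(t)]\|\leqslant C\min\bigl(1,e^{C|t|-cd(y,\bx)/2}\bigr).$$

Choose a smooth function of $\lambda$ which equals $1/\lambda$ for $|\lambda|\geqslant\ga_\C/2$. It is square integrable together with all its derivatives. So it can be written $\int F(t)e^{it\lambda}dt$, with $(1+|t|)^\ell F$ integrable for every $\ell$. The operator $\tilde O=\int F(t)O^*(t)\,dt$ then satisfies
$$H\tilde OP=(1-P)O^*P,\qquad\|[B(y),\tilde O]\|\leqslant C_\ell(1+d(y,\bx))^{-\ell}.$$
For $\Psi\in\Lau_k$ we have $B(y)\Psi=0$. Hence
$$\langle\Psi,O(1-P)\Phi\rangle=\langle H\tilde O\Psi,\Phi\rangle=\int\langle[B(y),\tilde O]\Psi,B(y)\Phi\rangle\,dy,$$
and the lemma follows.
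\end{proof}

\subsection{Twist operators}

We first need a law of large numbers which is uniform on $\Lau_k$.

\begin{lemme}\label{lem:lln}
Let $\mu=\om/\int\om$. For any continuous function $f$ and unit vectors $\Psi\in\Lau_k$,
$$\Bigl\|\Bigl(\frac1N\sum_if(x_i)-\int f\mu\Bigr)\Psi\Bigr\|\to0\qquad\text{uniformly in }\Psi .$$
\end{lemme}

\begin{proof}
Let $\mathbb E$ be the expectation for the probability density $|\Psi|^2$. Given $x_2,\dots,x_N$, the law of $x_1$ is $|s|^2\mu$, where $s\in\Hilb_k$ has triple zeros at $x_2,\dots,x_N$ and $3g$ further zeros. Jensen's inequality gives $\int|s|^2\log|s|^2\mu\geqslant0$ and $\int\log|s|^2\mu\leqslant0$. Since $G$ is bounded above, the Poincar\'e--Lelong formula implies
$$\log|s(x)|^2\leqslant\int\log|s|^2\mu+3\sum_{j\geqslant2}G(x,x_j)+C .$$
Integrating against $|s|^2\mu$ and using symmetry, we get $\mathbb E\sum_{i\neq j}-G(x_i,x_j)\leqslant CN$.

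Let $G_s$ be the image of $G$ under the heat flow at time $s>0$. It is smooth, and $G\leqslant G_s+Cs$. Therefore
$$\limsup_{k\to\infty}\ \mathbb E\Bigl[-N^{-2}\sum_{i,j}G_s(x_i,x_j)\Bigr]\leqslant Cs .$$
Now $-G_s$ is a positive multiple of $\sum\lambda^{-1}e^{-s\lambda}f_\lambda\otimes f_\lambda$, where the $f_\lambda$ are the non-constant Laplace eigenfunctions. Letting $s\to0$ proves the lemma for each $f_\lambda$. The general case follows by uniform approximation.
\end{proof}

Let $f:M\to U(1)$ be smooth. The closed form $\al_f=df/(2\pi if)$ has integral periods. By (P4), for large $k$ the operator $V_f=T_f(T_f^*T_f)^{-1/2}$ is a unitary of $\Hilb_k$, and $V_f=T_f+k^{-1}T_{f_1}+\bigo(k^{-2})$ for some smooth $f_1$. The \emph{twist operator} $U_f$ is the unitary of $\Fock_k$ induced by $V_f$.

\begin{prop}\label{prop:twist}
For smooth $f,f':M\to U(1)$ the following hold.
\begin{enumerate}
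\item $(1-P)U_fP$ and $(1-P)U_f^*P$ are $\bigo(k^{-1/2})$.
\item $U_fU_{f'}U_f^*U_{f'}^*P=\exp\bigl(\frac{2\pi i}3\int\al_f\wedge\al_{f'}\bigr)P+o(1)$.
\item If $f=1$ on an open set $U$, then $U_f$ commutes up to $\negl$ with the fields at $x$, uniformly for $x$ in compact subsets of $U$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\psi(x)U_f=U_f\psi_f(x)$, where $\psi_f(x)$ is the annihilation operator of the linear form $s\mapsto(V_fs)(x)$.

1. Use a normal chart at $x$. By \eqref{eq:radial},
$$f=f(x)+f_z\,z+f_{\con z}\,\partial_z(\varphi-\si)+\bigo\bigl(k^{-1}(1+|z|)^3\bigr),$$
where the constants $f_z$ and $f_{\con z}$ are $\bigo(k^{-1/2})$. Let $\chi$ be a fixed cutoff in the variable $\zeta$, equal to $1$ near $0$. An integration by parts shows that $\Pi(\chi s\,\partial_z(\varphi-\si))=\Pi(\partial_z(\chi s))$ for $s\in\Hilb_k$. Together with (P1), (P3) and $V_f-T_f=\bigo(k^{-1})$, this gives
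$$\psi_f(z)=f(x)\psi(z)+f_z\,z\psi(z)+f_{\con z}\,\psi'(z)+\bigo(k^{-1}),\qquad|z|\leqslant1 .$$
All terms are holomorphic in $z$, so we may differentiate at $0$. Since $\psi^2=(\psi')^2=0$,
$$(\psi_f\psi_f')(0)=f(x)^2(\psi\psi')(0)+f(x)f_{\con z}\,(\psi\psi')'(0)+\bigo(k^{-1}).$$
The first two terms annihilate $\Lau_k$. So $\|B(x)U_fP\|=\bigo(k^{-1})$ uniformly in $x$. The volume of $M$ is $\bigo(k)$, hence $PU_f^*HU_fP=\bigo(k^{-1})$. The gap now gives the first estimate. The two operators in the statement have the same Hilbert--Schmidt norm, which gives the second.

2. Define $F$ by $F\om=4\pi^2\al_f\wedge\al_{f'}$. By (P4),
$$V_fV_{f'}V_f^*V_{f'}^*=\exp(ik^{-1}T_F)+\bigo(k^{-2}).$$
On $\bigwedge^N\Hilb_k$ the error is multiplied by at most $N=\bigo(k)$. The exponential becomes $e^{iX}$, where $X$ is the compression of $k^{-1}\sum F(x_i)$. By Lemma \ref{lem:lln},
$$XP=\frac Nk\Bigl(\int F\mu\Bigr)P+o(1)=\frac{2\pi}3\Bigl(\int\al_f\wedge\al_{f'}\Bigr)P+o(1),$$
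and the claim follows.

3. Let $e\in\Hilb_k$ represent $s\mapsto s(x)$ or $s\mapsto\nabla s(x)$. By (P1), both $T_f$ and $T_f^*$ fix $e$ up to $\negl$. Hence so does $V_f^*$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:order}}

For $g=0$ the space $\Lau_k$ is a line and \eqref{eq:ltqo} is trivial. Let $g\geqslant1$. Any finite subset of $M$ lies in the interior of an embedded disc. By compactness of the powers of $M$, we may therefore assume that $\bx$ lies in a fixed compact subset of the interior of a fixed disc. Choose $f_1,\dots,f_{2g}:M\to U(1)$, equal to $1$ on this disc, whose classes form a symplectic basis of $H^1(M,\Z)$. Set $u_j=PU_{f_j}P$.

We claim that for large $k$ and any $Y\in\op{End}\Lau_k$,
\begin{equation}\label{eq:schur}
\|Y-3^{-g}(\op{tr}Y)\op{id}\|\leqslant C\sum_j\|[Y,u_j]\| .
\end{equation}
Suppose not. Identify $\Lau_k$ unitarily with $\C^{3^g}$ and pass to a limit along a subsequence. By Proposition \ref{prop:twist} we obtain unitaries $u_j$ such that $u_ju_{g+j}=e^{2\pi i/3}u_{g+j}u_j$ for $j\leqslant g$, all other pairs commuting. We also obtain a non-zero traceless $Y$ commuting with all of them. A non-zero invariant subspace contains a joint eigenvector of $u_1,\dots,u_g$. Applying powers of $u_{g+1},\dots,u_{2g}$ to it produces $3^g$ distinct joint eigenvalues. So the $u_j$ act irreducibly, which contradicts Schur's lemma. This proves \eqref{eq:schur}.

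Let $U$ be one of the $U_{f_j}$. By the third part of Proposition \ref{prop:twist}, $[O,U]=\negl$. For the same reason $B(y)UP$ and $B(y)U^*P$ are $\negl$ when $d(y,\bx)\leqslant ck^{1/2}$. Lemma \ref{lem:key} then shows that $PO(1-P)UP$ and $PO^*(1-P)U^*P$ are $\negl$. Hence $[POP,PUP]=\negl$, and \eqref{eq:ltqo} follows from \eqref{eq:schur}.

Combining \eqref{eq:ltqo} with Lemma \ref{lem:key}, we get for any unit vector $\Psi\in\Lau_k$ and any $\Phi\in\bigwedge^N\Hilb_k$
\begin{multline}\label{eq:screen}
|\langle\Psi,O\Phi\rangle-\langle O\rangle\langle\Psi,\Phi\rangle|\\
\leqslant C_\ell\int(1+d(y,\bx))^{-\ell}\|B(y)\Phi\|\,dy+\negl\|\Phi\| .
\end{multline}
Take $\Phi=O'\Psi$. Then $\|B(y)\Phi\|=\|[B(y),O']\Psi\|\leqslant Ce^{-cd(y,\bx')}$. Since all distances are $\bigo(k^{1/2})$, this proves \eqref{eq:cluster}. \qed

\section{Sum rules}\label{sec:sum}

\subsection{Local zero modes}

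Let $\Psi$ and $\Phi$ be smooth antisymmetric sections of $L_k^{\boxtimes N}$, with pointwise scalar product $(\Psi,\Phi)$. Set
$$\rho^{(p)}_{\Psi,\Phi}(x_1,\dots,x_p)=\frac{N!}{(N-p)!}\int(\Psi,\Phi)\,dx_{p+1}\cdots dx_N .$$
For holomorphic $\Psi$ and $\Phi$ this is $\langle\Psi,O\Phi\rangle$, where $O=\psi(x_1)^*\cdots\psi(x_p)^*\psi(x_p)\cdots\psi(x_1)$. The correlation functions of the Laughlin space are $\rho^{(p)}=\langle O\rangle$, so $\rho^{(1)}=\rho$. We also introduce
$$n_p(\bx,y)=\rho^{(p)}(\bx)\rho(y)-\rho^{(p+1)}(\bx,y).$$
We have $\rho^{(p+1)}(\bx,y)=\langle\psi(y)^*O\psi(y)\rangle$ and $[\psi(y)^*,O]=\bigo(e^{-cd(y,\bx)})$. So \eqref{eq:cluster} gives
\begin{equation}\label{eq:decay}
|n_p(\bx,y)|\leqslant C_\ell(1+d(y,\bx))^{-\ell}.
\end{equation}

Let $U\subset M$ be a fixed open set. We say that $\Phi$ is a \emph{zero mode over $U$} if it is holomorphic in $x_1$ whenever $x_1\in U$, and if $\nabla_1\Phi=0$ whenever $x_1=x_2\in U$. The next proposition extends local indistinguishability to such sections.

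\begin{prop}\label{prop:local}
If $\Psi\in\Lau_k$ and $\Phi$ is a zero mode over $U$, then
\begin{equation}\label{eq:local}
\rho^{(p)}_{\Psi,\Phi}=\langle\Psi,\Phi\rangle\,\rho^{(p)}+\negl\|\Psi\|\|\Phi\|
\end{equation}
uniformly on compact subsets of $U^p$.
\end{prop}

\begin{proof}
Let $\Phi'=\Pi^{\otimes N}\Phi$. Since $\Psi$ is holomorphic, projecting $\Phi$ in the integrated variables does not change $\rho^{(p)}_{\Psi,\Phi}$. Apply (P3) successively in the other $p$ variables. This gives $\rho^{(p)}_{\Psi,\Phi}=\langle\Psi,O\Phi'\rangle+\negl\|\Psi\|\|\Phi\|$. Applying (P3) in two variables gives in the same way $B(y)\Phi'=\negl\|\Phi\|$ for $y$ in compact subsets of $U$. We conclude with \eqref{eq:screen}.
\end{proof}

\subsection{Moments of the correlation hole}

Work in a normal chart with the magnetic coordinate $z$, and write $\partial=\partial_z$. Let $\chi$ be a fixed cutoff in the variable $\zeta$, equal to $1$ on a disc $U$. Let $v$ and $f$ be fixed holomorphic polynomials in $z$. For $\Psi\in\Lau_k$ set
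$$\Phi=\sum_i\chi(x_i)\bigl(v(z_i)\partial_i+f(z_i)\bigr)\Psi,$$
the derivatives being taken in the holomorphic frame. The vector field $v(z_1)\partial_1+v(z_2)\partial_2$ is tangent to the diagonal, so $\Phi$ is a zero mode over $U$. Its norm is at most $k^C\|\Psi\|$.

We have $(\Psi,\Phi)=\sum_i[\chi(v\partial+v\,\partial\varphi+f)]_i|\Psi|^2$. In an integrated variable, an integration by parts replaces the bracket by the function $\chi v\,\partial(\varphi-\si)-\partial(\chi v)+\chi f$. Insert this in \eqref{eq:local}, average over an orthonormal basis of $\Lau_k$, and use \eqref{eq:decay}. On compact subsets of $U^p$ we obtain
\begin{multline}\label{eq:sum}
\sum_{i\leqslant p}\bigl[v\partial+v\,\partial\varphi+f\bigr]_i\,\rho^{(p)}(\bx)\\
=\int_U\bigl(v\,\partial(\varphi-\si)-\partial v+f\bigr)(y)\,n_p(\bx,y)\,dy+\negl .
\end{multline}

We write $n=n_1$. This function is real and symmetric.

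\begin{lemme}\label{lem:moments}
The following hold uniformly in $x\in M$, with $z$ the magnetic coordinate of $y$ in a normal chart at $x$.
\begin{enumerate}
\item Let $F(z)$ have mean zero on each circle centred at $0$, and let $|F|\leqslant|z|^{-1}(1+|z|)^\ell$ for some $\ell$. Then $\int_UF\,n(x,y)\,dy=\bigo(k^{-3/2+\ep})$.
\item $k(\rho-\frac13)$ is bounded in $\mathcal C^1(M)$.
\item $\int_Un(x,y)\,dy=\rho(x)+\negl$ and $\int_U|z|^2n(x,y)\,dy=\frac13+\bigo(k^{-1})$.
\end{enumerate}
\end{lemme}

\begin{proof}
1. Take $v=z$, $f=0$ and $p=1,2$ in \eqref{eq:sum}, and keep the imaginary part. By \eqref{eq:radial}, $z\partial\varphi$ and $z\partial\si$ are real up to $\bigo(k^{-3/2}(1+|z|)^5)$. So on a smaller fixed disc the angular derivatives of $\rho(z)$ and $\rho^{(2)}(0,z)$ are $\bigo(k^{-3/2}(1+|z|)^5)$. Hence $n(0,z)e^\si$ differs from its circular mean by the same amount. By \eqref{eq:decay} this difference also decays rapidly. Interpolating between the two bounds, it is $\bigo(k^{-3/2+\ep}(1+|z|)^{-\ell})$ for every $\ep>0$ and $\ell$. The first assertion follows.

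2. Take $p=1$ and evaluate \eqref{eq:sum} at the origin. The choices $(v,f)=(0,1)$ and $(0,z)$ give $\int n=\rho(x)+\negl$ and $\int zn=\negl$. The choice $(1,0)$ gives $\partial\rho(0)=\int\partial(\varphi-\si)\,n+\negl$. By \eqref{eq:normal} and \eqref{eq:sigma},
$$\partial(\varphi-\si)=\text{const}\cdot\con z+2c_4k^{-1}z\con z^2+\bigo\bigl(k^{-\frac32}(1+|z|)^4\bigr).$$
With the first assertion, this shows that $\partial\rho(0)=\bigo(k^{-3/2})$. In the original metric this means $d\rho=\bigo(k^{-1})$. Finally the mean value of $\rho$ is $N/(k\deg L)=\frac13+\bigo(k^{-1})$.

3. The first formula has just been proved. The choice $(v,f)=(z,0)$ at the origin gives $\int(z\partial(\varphi-\si)-1)\,n=\negl$. The second formula follows from \eqref{eq:radial} and the second assertion.
\end{proof}

\section{Theta functions}\label{sec:hall}

In this section we prove Theorem \ref{theo:hall}. Along the way we obtain the Ward identity
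\begin{equation}\label{eq:ward}
Y:=\partial\rho-\rho\,\partial h-3\int\partial_xG(\cdot,y)\,\rho^{(2)}(\cdot,y)\,dy=\negl,
\end{equation}
where $h$ is the function of \eqref{eq:J}.

\subsection{Independence of the fluxes}

Each $\Theta_\al$ is isomorphic, as a Hermitian holomorphic bundle, to the translate of $\Theta$ by some $\tau\in\Jac M$, and every $\tau$ occurs. Similarly, $\Theta$ depends on $k$ only through a translation. Let $(\theta_a)$ be an orthonormal basis of $H^0(\Jac M,\Theta)$. Translate it by $\tau$ and set
$$\Psi_a=J\,\xi^*\theta_a,\qquad\Xi_{l,a}=J\,\xi^*(\nabla_l\theta_a),$$
where $\nabla_l$ is the covariant derivative along $\partial/\partial\xi_l$. These sections have bounded norms. The Gram matrix
$$\mathsf M_{ab}(\tau)=\langle\Psi_a,\Psi_b\rangle=\int_{M^N}(\theta_a,\theta_b)(\xi+\tau)\,|J|^2$$
is bounded in $\mathcal C^\infty(\Jac M)$, and its average over $\tau$ is the identity. We have $\partial_{\tau_l}\mathsf M_{ab}=\langle\Psi_a,\Xi_{l,b}\rangle$. Also $\op{tr}\mathsf M\geqslant c$, because $\Theta$ has no base point by Lefschetz's theorem.

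Denote by $\rho^{(p)}_\tau$ the correlation functions of the Laughlin space at $\tau$. We claim that
\begin{equation}\label{eq:Xi}
\rho^{(p)}_{\Psi_a,\Xi_{l,b}}=(\partial_{\tau_l}\mathsf M_{ab})\,\rho_\tau^{(p)}+\negl .
\end{equation}
Let $U$ be a disc containing the $p$ points, and let $F\in\mathcal C^\infty(M)$ satisfy $dF=\eta_l$ on $U$. Write $\Sigma=\sum_iF(x_i)$. Since $\con\partial\,\nabla_l\theta=-6\pi\theta\,d\con\xi_l$, the section $\Xi_{l,b}+6\pi\con\Sigma\,\Psi_b$ is a zero mode over $U$. So is $\Sigma\Psi_a$, and $(\Psi_a,\con\Sigma\,\Psi_b)$ is the complex conjugate of $(\Psi_b,\Sigma\Psi_a)$. Two applications of Proposition \ref{prop:local} give \eqref{eq:Xi}.

Let $R=\sum_a\rho^{(p)}_{\Psi_a,\Psi_a}$. By \eqref{eq:ltqo} and \eqref{eq:Xi},
$$R=(\op{tr}\mathsf M)\,\rho^{(p)}_\tau+\negl,\qquad\partial_{\tau_l}R=(\partial_{\tau_l}\op{tr}\mathsf M)\,\rho^{(p)}_\tau+\negl .$$
So the real function $R/\op{tr}\mathsf M$ has differential $\negl$ in $\tau$. It follows that $\rho^{(p)}_\tau$ is independent of $\tau$ up to $\negl$. The same holds for $\partial\rho_\tau$ by interpolation, because the $\mathcal C^2$ norm of $\rho_\tau$ is polynomially bounded in $k$. Hence it also holds for the one-form $Y$ of \eqref{eq:ward}.

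\subsection{Proof of Theorem \ref{theo:hall}}

Differentiate $(\Psi_a,\Psi_b)$ in $x_1$, using \eqref{eq:J}, and integrate over the other variables. This gives the exact identity
$$\partial\rho^{(1)}_{\Psi_a,\Psi_b}-\rho^{(1)}_{\Psi_a,\Psi_b}\partial h-3\int\partial_xG(\cdot,y)\,\rho^{(2)}_{\Psi_a,\Psi_b}(\cdot,y)\,dy=\sum_l\eta_l\,\rho^{(1)}_{\Psi_a,\Xi_{l,b}} .$$
By \eqref{eq:ltqo} and \eqref{eq:Xi} it becomes
$$\mathsf M(\tau)\,Y=\rho\sum_l\eta_l\,\partial_{\tau_l}\mathsf M(\tau)+\negl,$$
where $Y$ and $\rho$ may be taken at $\tau=0$. Averaging over $\tau$ proves \eqref{eq:ward}.

We substitute \eqref{eq:ward} back in the last equation. Since $\rho\geqslant\frac14$ by Lemma \ref{lem:moments} and the $\eta_l$ are linearly independent, we get $\partial_{\tau_l}\mathsf M=\negl$. As $\mathsf M$ is Hermitian, $d\mathsf M=\negl$. So $\mathsf M=\op{id}+\negl$, which is the first assertion. By interpolation this estimate holds in $\mathcal C^\infty(\Jac M)$.

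The spaces $H^0(\Jac M,\Theta_\al)$ and $\Lau_{k,\al}$ depend holomorphically on $\al^{0,1}$, and \eqref{eq:theta} is an isomorphism of holomorphic bundles. On both bundles the adiabatic connection is the Chern connection of the $L^2$ metric. So the two curvatures agree up to $\negl$.

It remains to do the classical computation for theta functions. Write $(\al')^{0,1}=\sum t'_l\con\eta_l$. The variation of $\theta$ in the direction $\al'$ solves $\con\partial\dot\theta=i\sum t'_l\,\theta\,d\con\xi_l$. Its component orthogonal to the holomorphic sections is therefore $-\frac i{6\pi}\sum t'_l\nabla_l\theta$. Since $\langle\nabla_l\theta,\nabla_m\tilde\theta\rangle=6\pi\delta_{lm}\langle\theta,\tilde\theta\rangle$, the curvature is the scalar
$$\frac1{6\pi}\sum_l\bigl(\con{t'_l}\,t''_l-\con{t''_l}\,t'_l\bigr)=\frac i{6\pi}\int_M\al'\wedge\al'' .$$
This completes the proof. \qed

\section{The density}\label{sec:density}

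In this section, norms of forms and vector fields refer to the original metric. We use the coordinate $\zeta$ of a normal chart at $x$, and $\zeta'$ is the coordinate of $y$. We write $\simeq$ for equality up to $\bigo(k^{-3/2+\ep})$. By \eqref{eq:decay}, integrals against $n$ may be restricted to any fixed neighbourhood of the diagonal. Lemma \ref{lem:moments} has the following consequence. If $F(\zeta')$ is bounded and its circular mean is $F_0+F_1|\zeta'|^2+\bigo(|\zeta'|^3)$, then
\begin{equation}\label{eq:rule}
\int F\,n(x,y)\,dy\simeq\rho(x)F_0+\frac{F_1}{3k}.
\end{equation}

\subsection{The regular part of the Green function}

Let $D$ be Calabi's diastasis of $\om$. In a chart,
$$D=\varphi_L(\zeta)+\varphi_L(\zeta')-2\op{Re}\tilde\varphi_L(\zeta,\con{\zeta'}),$$
where $\tilde\varphi_L$ is an almost holomorphic extension of $\varphi_L$. Up to functions which are flat along the diagonal, this does not depend on any choice. We fix a symmetric representative near the diagonal. The function $\kappa=\log(D/|\zeta-\zeta'|^2)$ is smooth and equals $\si$ on the diagonal. By \eqref{eq:normal}, up to terms of order four,
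$$\kappa=c_4|\zeta+\zeta'|^2+2\op{Re}\bigl[c_5(\zeta^2+\zeta\zeta'+\zeta'^2)(\con\zeta+\con{\zeta'})\bigr].$$
So at $\zeta=0$, up to $\bigo(|\zeta'|^3)$,
\begin{equation}\label{eq:kappa}
\begin{split}
\partial_\zeta\kappa&=c_4\con{\zeta'}+c_5|\zeta'|^2+\con c_5\con{\zeta'}^2,\\
\partial_{\zeta'}\kappa&=c_4\con{\zeta'}+2c_5|\zeta'|^2+\con c_5\con{\zeta'}^2 .
\end{split}
\end{equation}

Write $G=\log D+G_0$. The function $G_0$ is smooth and symmetric near the diagonal. Set $g_0(x)=G_0(x,x)$. Formula \eqref{eq:green} gives $i\partial\con\partial$ of the smooth function $G_0+\kappa=G-\log|\zeta-\zeta'|^2$. Restricting it to the diagonal, we find
\begin{equation}\label{eq:robin}
\Box g_0=S+2\beta-\frac2{\deg L}.
\end{equation}
The same formula shows that $\partial_{\zeta'}\partial_{\con{\zeta'}}(G_0+\kappa)$ does not depend on $\zeta$. So by \eqref{eq:kappa} and \eqref{eq:sigma}, the coefficient of $|\zeta'|^2$ in $\partial_\zeta G_0(0,\zeta')$ is $-c_5=\frac1{12}\partial_\zeta S$. Now \eqref{eq:rule} gives
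\begin{equation}\label{eq:reg}
\int\partial_xG_0(x,y)\,n(x,y)\,dy\simeq\frac12\rho\,\partial g_0+\frac{\partial S}{36k}.
\end{equation}

Introduce
$$W=3\int G(\cdot,y)\rho(y)\,dy+h-\frac32g_0,\qquad I(x)=\int\partial_x\log D(x,y)\,n(x,y)\,dy .$$
By \eqref{eq:J} and \eqref{eq:robin}, the function $\beta$ cancels in $\Box W$:
\begin{equation}\label{eq:W}
\Box W=3k\rho-k-a-\tfrac32S .
\end{equation}
Substituting $\rho^{(2)}=\rho\otimes\rho-n$ and \eqref{eq:reg} in the Ward identity \eqref{eq:ward}, we get
\begin{equation}\label{eq:ward2}
\rho\,\partial W\simeq\partial\rho+3I+\frac{\partial S}{12k}.
\end{equation}

\subsection{The singular part}

\begin{lemme}\label{lem:I}
We have $I=\bigo(k^{-1+\ep})$ uniformly on $M$. Moreover $\int I(v)\,\om\simeq-\frac12\int\partial\rho(v)\,\om$, uniformly for vector fields $v$ of type $(1,0)$ bounded in $\mathcal C^4$.
\end{lemme}

\begin{proof}
At $\zeta=0$ we have $\partial_\zeta\log D=-1/\zeta'+\partial_\zeta\kappa$. The first term is $-k^{1/2}/z$, and it contributes $\bigo(k^{-1+\ep})$ by the first part of Lemma \ref{lem:moments}. The second contributes $\bigo(k^{-1})$ by \eqref{eq:rule} and \eqref{eq:kappa}.

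Since $n$ and $D$ are symmetric,
$$\int I(v)\,\om=\frac12\int\Bigl(\int F_x(y)\,n(x,y)\,dy\Bigr)\om_x,$$
where, in a normal chart at $x$,
$$F_x(\zeta')=\frac{v(\zeta')-v(0)}{\zeta'}+v(0)\,\partial_\zeta\kappa(0,\zeta')+v(\zeta')\,\partial_{\zeta'}\kappa(0,\zeta').$$
This function is bounded. By \eqref{eq:kappa}, its circular mean has the coefficients
$$F_0=\partial_\zeta v(0),\qquad F_1=\bigl(\tfrac12\partial_\zeta^2\partial_{\con\zeta}v+c_4\partial_\zeta v+3c_5v\bigr)(0).$$
Recall that $\op{div}v=\partial_\zeta v+v\,\partial_\zeta\si$. By \eqref{eq:sigma}, at the origin we have
$$\op{div}(Sv)=-4c_4\partial_\zeta v-12c_5v,\qquad\Box\op{div}v=\partial_\zeta^2\partial_{\con\zeta}v-\op{div}(Sv).$$
So $F_0=\op{div}v$ and $F_1=\frac12\Box\op{div}v+\frac14\op{div}(Sv)$. The integral of $F_1$ over $M$ vanishes. By \eqref{eq:rule}, $\int I(v)\,\om\simeq\frac12\int\rho\op{div}v\,\om$, and we integrate by parts.
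\end{proof}

\subsection{Proofs of Theorem \ref{theo:density} and Corollary \ref{cor:Z}}

\begin{proof}[Proof of Theorem \ref{theo:density}]
By \eqref{eq:ward2} and Lemmas \ref{lem:moments} and \ref{lem:I}, we have $\partial W=\bigo(k^{-1+\ep})$ uniformly. So we may replace the factor $\rho$ by $\frac13$ on the left of \eqref{eq:ward2}. Using the second part of Lemma \ref{lem:I}, we find in the dual of $\mathcal C^4$
$$\partial W\simeq-\frac32\partial\rho+\frac{\partial S}{4k}.$$
Apply $\con\partial$ and use \eqref{eq:W}. In the dual of $\mathcal C^5$ this gives
\begin{equation}\label{eq:last}
k\rho\simeq\frac k3+\frac a3+\frac S2-\frac12\Box\rho+\frac{\Box S}{12k}.
\end{equation}
Since $\rho=\frac13+\bigo(k^{-1})$, it follows that $k(\rho-\frac13)=\frac a3+\frac S2+\bigo(k^{-1})$ in the dual of $\mathcal C^5$. The left-hand side is bounded in $\mathcal C^1$, so it converges uniformly. This is the first assertion.

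Substitute this expression of $\rho$ in the term $\Box\rho$ of \eqref{eq:last}. The coefficient of $k^{-1}$ becomes $\Box\bigl(-\frac a6-\frac S4+\frac S{12}\bigr)=-\frac16\Box(a+S)$, which proves \eqref{eq:density}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Z}]
Let $\Box_t$ and $\rho_t$ correspond to $\om_t$, and write $\om_t=e^{\lambda_t}\om$. Then $\dot\lambda_t=\Box_tu$. Differentiating the Gram matrix and using \eqref{eq:density}, which is uniform in $t$, we get
\begin{align*}
\frac d{dt}\log Z_k&=\frac1{2\pi}\int(-ku+\Box_tu)\,k\rho_t\,\om_t\\
&=-\frac1{2\pi}\int u\Bigl(\frac{k^2}3+\frac{kS_t}2\Bigr)\om_t+\frac1{2\pi}\Bigl(\frac16+\frac12\Bigr)\int\dot\lambda_tS_t\,\om_t+\bigo(k^{-\frac12+\ep}).
\end{align*}
Since $S_t\om_t=(S-\Box\lambda_t)\om$, the last integral is the derivative of $\int(S\lambda_t+\frac14|d\lambda_t|^2)\om$. It remains to integrate over $t\in[0,1]$.
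\end{proof}

\end{document}
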